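\documentclass[twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
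\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

\begin{document}

\title{A Hilbert--Mumford criterion for singularities of nullcones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be an arbitrary representation of a connected complex reductive group. We compute all multiplier ideals of the nullcone of $V$, and of the unstable locus attached to any character, in terms of one-parameter subgroups. We deduce a necessary and sufficient condition for the nullcone to be a complete intersection with rational singularities. Given the degrees of the basic invariants, it is checked by finitely many rank computations. For every quiver and stability $\theta$, the log canonical threshold of the unstable locus is the minimum of $\ext(\beta,\alpha-\beta)/\theta(\beta)$. We also prove two conjectures of L\H{o}rincz on zero sets of semi-invariants.
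\end{abstract}

\section*{Introduction}

The nilpotent cone of a semisimple Lie algebra is a normal complete intersection \cite{kostant} with rational singularities \cite{hess1}. Other nullcones need not even be reduced \cite{ks}. For quivers with a prehomogeneous dimension vector the subject goes back to \cite{cw}. When the multiplicities in the generic representation are large, the nullcone is an irreducible complete intersection \cite{rz1,rz2} and is reduced \cite{lor}. In \cite{lor} L\H{o}rincz asked when such zero sets have rational singularities. Using $b$-functions, he obtained results for hypersurfaces over tame quivers and for some further families, and he stated two conjectures.

The Hilbert--Mumford criterion describes the nullcone as a set by means of one-parameter subgroups. We show that one-parameter subgroups also determine its multiplier ideals, for every representation of every connected reductive group. This is Theorem \ref{thm:main}, the main result of Section \ref{sec:mult}. The formula involves only the weights, the roots and one rank condition. It requires no knowledge of the invariants, no $b$-function and no prehomogeneity. Formulas of this type were known for monomial ideals \cite{howald} and for generic determinantal ideals \cite{johnson,docampo}. We are not aware of an earlier one for general nullcones.

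In Section \ref{sec:rat} we answer L\H{o}rincz's question for all representations: Theorem \ref{thm:rat} decides whether the nullcone is a complete intersection with rational singularities. It does not decide rationality for nullcones that are not complete intersections. We also prove his conjectural criterion in terms of $b$-functions of several variables (Corollary \ref{cor:b}).

In Section \ref{sec:quiv} we turn to quivers. There the multiplier ideals are intersections of symbolic powers (Theorem \ref{thm:quiver}), and both log canonicity and the rationality of hypersurfaces reduce to counting dimensions (Theorem \ref{thm:bn}). Lastly, a separate argument shows that for large multiplicities all zero sets of fundamental semi-invariants have rational singularities (Theorem \ref{thm:stable}). The case of one semi-invariant is \cite[Conjecture 1]{lor}.

The choice of a shortest one-parameter subgroup in Proposition \ref{prop:key} is modelled on \cite{kempf,hess2}, and the modifications of lattices on \cite{langton}. The function $\Phi$ below is known as the width of a grade restriction window \cite{hls}. We rely on Musta\c{t}\u{a}'s jet criterion \cite{mus}, which was applied to moment maps in \cite{budur,hss}. The incidence variety in Theorem \ref{thm:stable} is an instance of the Kempf--Lascoux--Weyman technique \cite{weyman}.

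\begin{notation}
We work over $\C$ and put $x_+=\max\{x,0\}$. Throughout, $G$ is a connected reductive group with Lie algebra $\g$ and maximal torus $\TT$, and $V$ is a finite dimensional $G$-module. We write $\wt(V)$ for its weights, listed with multiplicity. For $\xi\in X_*(\TT)\otimes\Q$, the sum of the weight spaces $V_\chi$ with $\chi(\xi)\geq 0$ is $V_{\xi\geq 0}$, and similarly for other inequalities. For a discrete valuation ring $O$ we put $V(O)=V\otimes O$, and a bar denotes reduction modulo the maximal ideal.
\end{notation}

\section{Preliminaries}

Fix a non-trivial character $\theta$ of $G$, and put
\[\SI_k=\{f\in\C[V] : f(gv)=\theta(g)^kf(v)\text{ for all }g\in G\}.\]
We assume that $\SI_k\neq0$ for some $k>0$. A point is \emph{unstable} if all $\SI_k$ with $k>0$ vanish at it, and \emph{semistable} otherwise. To obtain the nullcone of a group $G_0$, take $G=G_0\times\C^*$, with $\C^*$ acting by scalars, and let $\theta$ be the second projection. Then $\SI_k$ is the space of $G_0$-invariants of degree $k$.

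By a \emph{valuation} we mean $w=q\cdot\ord_E$, where $q\in\Q_{>0}$ and $E$ is a prime divisor on a smooth variety $V'$ with a proper birational map to $V$. Its \emph{centre} is the image of $E$, and its log discrepancy is $A(w)=q(1+\ord_EK_{V'/V})$. Put
\[w(\fa_\theta)=\min\{w(f)/k : k>0,\ 0\neq f\in\SI_k\}.\]
The algebra $\bigoplus_{k\geq0}\SI_k$ is finitely generated, so $\fa_\theta$ is the formal $k$-th root of the ideal generated by $\SI_k$, for $k$ sufficiently divisible. The multiplier ideals and the log canonical threshold are
\[\mathcal J(\fa_\theta^c)=\{h\in\C[V] : w(h)+A(w)>c\,w(\fa_\theta)\text{ for all }w\},\qquad \lct(\fa_\theta)=\inf_w\frac{A(w)}{w(\fa_\theta)}.\]
For $c=\lct(\fa_\theta)$, the centres of the valuations with $A(w)=c\,w(\fa_\theta)$ are the \emph{log canonical centres}. There are finitely many of them, so each is $G$-stable.

The quotient of the semistable locus is projective over $\operatorname{Spec}\C[V]^G$. Hence the valuative criterion for good quotients \cite[Theorem A.8]{ahh} gives semistable reduction:

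\begin{theorem}\label{thm:ss}
Let $\kappa\supset\C$ be an algebraically closed field, and let $v\in V(\kappa[[\tau]])$ be semistable over $\kappa((\tau))$. After replacing $\tau$ by a root of $\tau$, there is $g\in G(\kappa((\tau)))$ such that $g^{-1}v$ lies in $V(\kappa[[\tau]])$ and has semistable reduction.
\end{theorem}

We need two facts about arcs. First, by \cite{elm}, an irreducible closed cylinder $C$ of arcs in $V$ that does not dominate $V$ defines a valuation $\ord_C$ with $A(\ord_C)\leq\codim C$. Conversely, every $w=q\cdot\ord_E$ with $q$ integral equals $\ord_C$ for such a cylinder with $\codim C=A(w)$, which is stable under rescaling the parameter. Second, a local complete intersection variety has rational singularities iff all its jet schemes are irreducible \cite[Theorem 0.1]{mus}. We combine these as follows.

\begin{lemma}\label{lem:jets}
Let $Z$ be the scheme defined by $f_1,\dots,f_n\in\C[V]$. Let $d_1,\dots,d_n$ be positive integers with sum $r$. The following are equivalent:
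\begin{itemize}
\item[(a)] $Z$ has pure codimension $n$ and rational singularities.
\item[(b)] $A(w)\geq\sum_i w(f_i)$ for all $w$ centred in $Z$, and the inequality is strict unless the centre has codimension $n$.
\item[(c)] The same holds with $r\cdot\min_i w(f_i)/d_i$ in place of $\sum_i w(f_i)$.
\end{itemize}
The weak inequalities in (b) or (c) alone imply that $Z$ is reduced of pure codimension $n$.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible closed cylinder, stable under rescaling, on which $\ord f_i\geq l_i\geq1$. It contains constant arcs in $Z$. So for $m_i\geq l_i$, the conditions $\ord f_i\geq m_i$ cut out a non-empty subset of $C$, and each component $C'$ of this subset satisfies
\begin{equation}\label{eq:cut}
\codim C'\leq\codim C+\textstyle\sum_i(m_i-l_i).
\end{equation}
Let $Z^{(m)}$ be the cylinder where all $f_i$ have order at least $m$.

Assume (a), and take $w=\ord_C$ with $\codim C=A(w)$. Apply (\ref{eq:cut}) with $l_i=w(f_i)$ and $m_i=m=\max_j l_j$. Over each component of $Z$ the cylinder $Z^{(m)}$ is irreducible of codimension $nm$. Hence $A(w)\geq\sum l_i$, and equality forces $C'$ to dominate a component of $Z$. This gives (b), which clearly implies (c).

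Assume the weak inequalities in (c), and let $C$ be a component of $Z^{(m)}$, so that $\codim C\leq nm$. Apply (\ref{eq:cut}) with $l_i=m$ and $m_i=d_im$. We get
\[rm\leq A(\ord_{C'})\leq\codim C'\leq\codim C+rm-nm\leq rm.\]
Thus $\codim C=nm$. For $m=1$ this says that $Z$ is a complete intersection. For $m=2$ it shows that $Z$ is generically reduced, hence reduced. If all of (c) holds, the centre of $\ord_{C'}$ has codimension $n$, so every component of $Z^{(m)}$ dominates a component of $Z$. For $m=2$ this shows that $Z$ is smooth in codimension one, hence normal. The jet schemes of each component of $Z$ are therefore irreducible, and (a) follows.
\end{proof}

\section{On the multiplier ideals of the nullcone}\label{sec:mult}

\begin{definition}
For $\xi\in X_*(\TT)\otimes\Q$ put
\[\Phi(\xi)=\sum_{\chi\in\wt(V)}\chi(\xi)_+\;-\sum_{\chi\in\wt(\g)}\chi(\xi)_+.\]
We call $\xi$ \emph{free} if for some $u\in V_{\xi\geq0}$ the linear map $\g_{\xi>0}\to V$, $X\mapsto Xu$, is injective. Let $\val_\xi$ be the monomial order function giving weight $\chi(\xi)_+$ to the coordinates on $V_\chi$, and put
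\[\nu_\xi(h)=\min_{g\in G}\val_\xi(h\circ g),\qquad h\in\C[V].\]
\end{definition}

These notions do not involve $\theta$. They are homogeneous in $\xi$, so in proofs we may take $\xi$ integral. In that case, let $O\supset\C$ be a discrete valuation ring with uniformizer $\tau$, and put
\[\Lambda_\xi=V(O)\cap\xi(\tau)V(O)=\bigoplus_\chi\tau^{\chi(\xi)_+}V_\chi(O).\]
Define $\fk_\xi\subset\g(O)$ in the same way. Then $\fk_\xi\Lambda_\xi\subset\Lambda_\xi$, and the reductions of $\Lambda_\xi$ and $\fk_\xi$ are $V_{\xi\leq0}$ and $\g_{\xi\leq0}$. For $y\in\Lambda_\xi$ we have the map
\[\mu_y:\g(O)/\fk_\xi\longrightarrow V(O)/\Lambda_\xi,\qquad X\mapsto Xy.\]
Comparing the lengths of its source and target, we see that
\begin{equation}\label{eq:length}
\operatorname{length}\,V(O)/(\Lambda_\xi+\g(O)y)\geq\Phi(\xi),\quad\text{with equality if $\mu_y$ is injective.}
\end{equation}

Next, we express log discrepancies as lengths. Let $w=m\cdot\ord_E$ with $m$ integral, and let $N=\dim V$. In the local ring of $E$ choose a uniformizer $\pi$ and elements $z_2,\dots,z_N$ that reduce to a transcendence basis of the residue field. Let $\kappa$ be the algebraic closure of $\C(z_2,\dots,z_N)$. The local ring embeds in $O=\kappa[[\tau]]$, where $\tau^m=\pi$. This gives a point $v\in V(O)$ with $\ord_\tau h(v)=w(h)$ for all $h$, which we call the \emph{point of $w$}. Put $\delta_1=\pi\partial_\pi$ and $\delta_i=\partial/\partial z_i$ for $i\geq2$. These derivations extend to $O$ and preserve each ideal $\tau^jO$. The volume form of $V$ is a unit times $\pi^{A(\ord_E)}\,d\log\pi\wedge dz_2\wedge\dots\wedge dz_N$. Hence
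\begin{equation}\label{eq:jac}
A(w)=\ord_\tau\det(\delta_1v,\dots,\delta_Nv)=\operatorname{length}\,V(O)\big/\textstyle\sum_iO\,\delta_iv.
\end{equation}

\begin{lemma}\label{lem:upper}
Suppose $\theta(\xi)>0$. Then $\nu_\xi$ is a valuation with centre $G\cdot V_{\xi\leq0}$, and $\nu_\xi(\fa_\theta)\geq\theta(\xi)$. If $\xi$ is free, then $A(\nu_\xi)\leq\Phi(\xi)$.
\end{lemma}

\begin{proof}
Consider the dominant map
\[\C\times G\times V\to V,\qquad(\tau,g,x)\mapsto v=gy,\qquad y=\textstyle\sum_\chi\tau^{\chi(\xi)_+}x_\chi.\]
Let $O'$ be the local ring of the divisor $\tau=0$. Then $\nu_\xi$ is the restriction of $\ord_\tau$ to $\C(V)$. We have $y=\xi(\tau)u$, where $u\in V(O')$ reduces to the generic point of $V_{\xi\geq0}$. So $f(v)=\theta(g)^k\tau^{k\theta(\xi)}f(u)$ for $f\in\SI_k$, and $\nu_\xi(\fa_\theta)\geq\theta(\xi)$. In particular the restriction is non-trivial, so it is divisorial by Zariski's lemma \cite[Lemma 2.45]{km}. Its centre is $G\cdot V_{\xi\leq0}$, which is closed because $V_{\xi\leq0}$ is stable under a parabolic subgroup.

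Suppose $\xi$ is free, and take $X\in\g(O')\setminus\fk_\xi$. Then $X'=\operatorname{Ad}(\xi(\tau)^{-1})X$ has a pole, and its leading coefficient $X_0$ lies in $\g_{\xi>0}$. Since $X_0\bar u\neq0$, the vector $X'u$ also has a pole, so $Xy\notin\Lambda_\xi$. Thus $\mu_y$ is injective.

Let $\pi,z_i,\delta_i$ be chosen for $\nu_\xi$ as above. A derivation $\delta$ of $O'$ with $\delta\tau=0$ preserves every power of the maximal ideal. It restricts to $(\delta\pi/\pi)\delta_1+\sum_{i\geq2}(\delta z_i)\delta_i$ on $\C(V)$, so $\delta v\in\sum_iO'\delta_iv$. Differentiating in the directions of $x$ and $g$, we obtain
\[g\,(\Lambda_\xi+\g(O')y)\subset\textstyle\sum_iO'\delta_iv.\]
The right side has colength $A(\nu_\xi)$ in $V(O')$, and the left side has colength $\Phi(\xi)$ by (\ref{eq:length}).
\end{proof}

\begin{lemma}\label{lem:lower}
Let $v\in V(O)$ be the point of a valuation $w$ with centre $W$. Suppose $\xi$ is integral and $v=gy$ with $g\in G(O)$ and $y\in\Lambda_\xi$. Then $w(h)\geq\nu_\xi(h)$ for all $h\in\C[V]$, and $A(w)\geq\Phi(\xi)$. If $A(w)=\Phi(\xi)$, then $G\cdot W$ is dense in $G\cdot V_{\xi\leq0}$.
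\end{lemma}

\begin{proof}
The function $h\circ g$ is an $O$-linear combination of functions $h\circ g_j$ with $g_j\in G(\C)$. Each of these has order at least $\nu_\xi(h)$ at $y$, which gives the first claim. Next,
\[g^{-1}\delta_iv=\delta_iy+(g^{-1}\delta_ig)\,y\in\Lambda_\xi+\g(O)y,\]
so $A(w)\geq\Phi(\xi)$ by (\ref{eq:length}) and (\ref{eq:jac}).

Since $\bar g\bar y$ is the generic point of $W$, we have $W\subset G\cdot V_{\xi\leq0}$. Let $P^-$ be the parabolic subgroup with Lie algebra $\g_{\xi\leq0}$. Let $\Sigma\subset V_{\xi\leq0}$ be the smallest $P^-$-stable closed subvariety defined over $\C$ that contains the $\kappa$-point $\bar y$. Then $\Sigma\subset\overline{G\cdot W}$, and $\bar y$ is a smooth point of $\Sigma$ by minimality. The tangent space $T_{\bar y}\Sigma$ contains $\g_{\xi\leq0}\,\bar y$ and the reductions of all $\delta_iy$. Hence
\[\Lambda'=\{z\in\Lambda_\xi:\bar z\in T_{\bar y}\Sigma\}\]
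contains $\fk_\xi y$ and all $\delta_iy$. If $\Sigma\neq V_{\xi\leq0}$, then $\Lambda'\subsetneq\Lambda_\xi$, and the same estimate with $\Lambda'$ in place of $\Lambda_\xi$ gives $A(w)>\Phi(\xi)$.
\end{proof}

The main point is that $\xi$ can be chosen to be free.

\begin{proposition}\label{prop:key}
Let $w$ be a valuation with centre $W$ and $w(\fa_\theta)>0$. There is a free $\xi$ with
\[\theta(\xi)=w(\fa_\theta),\qquad\nu_\xi\leq w\ \text{ on }\C[V],\qquad\Phi(\xi)\leq A(w).\]
If $\Phi(\xi)=A(w)$, then $G\cdot W$ is dense in $G\cdot V_{\xi\leq0}$.
\end{proposition}

\begin{proof}
We may replace $w$ by a multiple. By Theorem \ref{thm:ss} and the Cartan decomposition, we can then write the point of $w$ as $v=g\,\xi(\tau)u$. Here $g\in G(O)$, $\xi\in X_*(\TT)$, and $u\in V(O)$ has semistable reduction, so $\theta(\xi)=w(\fa_\theta)$. Therefore one of the rational polyhedra
\[\Pi_g=\{\xi\in X_*(\TT)\otimes\mathbb R:\ \theta(\xi)=w(\fa_\theta),\ \ \chi(\xi)\leq\ord_\tau(g^{-1}v)_\chi\text{ for all }\chi\},\qquad g\in G(O),\]
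is non-empty.

Fix a faithful $G$-module $F$, and use the inner product $(\xi,\eta)=\Tr_F(\xi\eta)$. The orders defining $\Pi_g$ are non-negative integers or $\infty$, so the $\Pi_g$ have only finitely many different intersections with a given ball. Hence $\bigcup_g\Pi_g$ has a point $\xi$ of minimal norm, and $\xi$ is rational. Say $\xi\in\Pi_g$, and put $y=g^{-1}v$. Choose $m$ with $m\xi$ integral, and put $s=\tau^{1/m}$. Lemma \ref{lem:lower}, applied to $mw$ and $m\xi$ over $\kappa[[s]]$, gives all the assertions except that $\xi$ is free.

Write $\xi(\tau)$ for $(m\xi)(s)$, and put $u=\xi(\tau)^{-1}y\in V(\kappa[[s]])$. If $\bar u_\chi\neq0$, then $\chi(\xi)=\ord_\tau y_\chi$ is a non-negative integer. So $\bar u$ lies in $V_{\xi\geq0}$ and is fixed by $\sigma=(m\xi)(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity. From now on we work over $\kappa$. Freeness is a rank condition, so it suffices to show that no non-zero $X\in\g_{\xi>0}$ kills $\bar u$. Suppose such an $X$ exists. We may take it to be an eigenvector of $\sigma$.

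\emph{Step 1: a direction in which to move $\xi$.} By the graded Jacobson--Morozov theorem, $X$ is the raising element of an $\mathfrak{sl}_2$-triple whose semisimple element is fixed by $\sigma$. The corresponding one-parameter subgroup $\eta_0$ lies in the identity component $L$ of the centralizer of $\sigma$. Since $X\bar u=0$, we have $\bar u\in V_{\eta_0\geq0}$.

Let $P$ and $P_0$ be the parabolic subgroups of $L$ on whose Lie algebras $\xi$ and $\eta_0$, respectively, have non-negative weights. They contain a common maximal torus. So there are $p\in P$, and $q$ in the unipotent radical of $P_0$, such that $\eta=pq\,\eta_0\,(pq)^{-1}$ lies in $\TT$. Then
\[p\bar u\in V_{\eta\geq0},\qquad\theta(\eta)=0.\]
The element $X'=\operatorname{Ad}(pq)X$ is the component of $\eta$-weight $2$ of $\operatorname{Ad}(p)X\in\g_{\xi>0}$. Therefore $X'\in\g_{\xi>0}$, and $X'$ is the raising element of an $\mathfrak{sl}_2$-triple with semisimple element $\eta$.

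\emph{Step 2: we have $(\xi,\eta)>0$.} Each subspace $F_{\xi\geq a}$ is stable under $\eta$ and $X'$. On such a subspace the trace of $\eta$ is non-negative, and it vanishes only if the subspace is an $\mathfrak{sl}_2$-submodule. Since $\Tr_F\eta=0$, we get
\[(\xi,\eta)=\int_{\mathbb R}\Tr(\eta\,|\,F_{\xi\geq a})\,da\geq0.\]
If equality held, the $F_{\xi\geq a}$ would form a filtration by $\mathfrak{sl}_2$-submodules with $X'$ acting by zero on the successive quotients. Complete reducibility would then give $X'=0$.

\emph{Step 3: a shorter point.} The element $\tilde p=\xi(\tau)\,p\,\xi(\tau)^{-1}$ lies in $G(\kappa[[s]])$ because $p\in P$. It is invariant under $s\mapsto\zeta s$ because $p$ commutes with $\sigma$. Thus $\tilde p\in G(O)$. From $\tilde py=\xi(\tau)pu$ we get $\ord_\tau(\tilde py)_\chi\geq\chi(\xi)$ for all $\chi$. Equality holds only if $(p\bar u)_\chi\neq0$, and in that case $\chi(\eta)\geq0$. Hence $\xi-\epsilon\eta\in\Pi_{g\tilde p^{-1}}$ for small $\epsilon>0$. By Step 2 this point is shorter than $\xi$, a contradiction.
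\end{proof}

\begin{theorem}\label{thm:main}
For every $G$, $V$, $\theta$ as above and every $c>0$,
\[\mathcal J(\fa_\theta^c)=\{h\in\C[V]:\ \nu_\xi(h)+\Phi(\xi)>c\,\theta(\xi)\ \text{ for all free $\xi$ with }\theta(\xi)>0\}.\]
In particular,
\[\lct(\fa_\theta)=\min\left\{\frac{\Phi(\xi)}{\theta(\xi)}:\ \xi\text{ free},\ \theta(\xi)>0\right\}.\]
\end{theorem}

\begin{proof}
If $h\in\mathcal J(\fa_\theta^c)$, then it satisfies the stated inequalities by Lemma \ref{lem:upper}. Conversely, suppose it satisfies them, and let $w$ be a valuation with $w(\fa_\theta)>0$. With $\xi$ as in Proposition \ref{prop:key},
\[w(h)+A(w)\geq\nu_\xi(h)+\Phi(\xi)>c\,\theta(\xi)=c\,w(\fa_\theta).\]
Valuations with $w(\fa_\theta)=0$ impose no condition. Taking $h=1$ gives the formula for the threshold, as an infimum.

The hyperplanes $\chi(\xi)=0$, for $\chi$ a weight of $V$ or of $\g$, cut $X_*(\TT)\otimes\Q$ into finitely many cones. Freeness is constant on each relatively open cone. It passes to the closure, since there $V_{\xi\geq0}$ can only grow and $\g_{\xi>0}$ can only shrink. On a free cone $\Phi$ is linear, and it is non-negative by (\ref{eq:length}) and the injectivity of $\mu_y$ shown in Lemma \ref{lem:upper}. So the infimum is attained at one of finitely many generators of these cones.
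\end{proof}

\begin{remark}
If $G$ is a torus, every $\xi$ is free, and we recover Howald's theorem \cite{howald} for the monomial ideals $\fa_\theta$. Every $\xi$ is also free when $V=\g\oplus V'$, as one sees by taking for $u$ a regular element of the Lie algebra of $\TT$. In that case $\Phi$ is the function attached to the action of $\TT$ on $V'$.
\end{remark}

\begin{example}
Consider the nullcone of $\SL_n$ on forms of degree $d$ in $n\geq2$ variables, where $d\geq\max\{3,2n-2\}$. Up to scaling and the Weyl group, $\xi$ has weight $1-\underline m\cdot\underline a$ on the monomial $x^{\underline m}$, where $a_1\geq\dots\geq a_n$ and $\sum a_i=0$. Then $\theta(\xi)=1$ and
\[\Phi(\xi)=\dim V+\sum_{\underline m}(\underline m\cdot\underline a-1)_+-\sum_i2(n-i)a_i.\]
Keeping only the monomials $x_i^d$, the middle sum is at least $\sum_i\frac{2(n-i)}d(da_i-1)$. So $\Phi(\xi)\geq\dim V-n(n-1)/d$. Equality holds for $\underline a=(1,\dots,1,1-n)/d$. This $\xi$ is free, because $V_{\xi\geq0}=V$ and a general form has finite stabilizer. Thus
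\[\lct(\fa_\theta)=\binom{n+d-1}{d}-\frac{n(n-1)}d,\]
although generators of the ring of invariants are known only in a few cases. For binary cubics we get $10/3$. This is the familiar threshold $5/6$ of the discriminant, multiplied by its degree.
\end{example}

\section{Rational singularities of nullcones}\label{sec:rat}

Let $f_i\in\SI_{d_i}$, for $i=1,\dots,n$ and $d_i\geq1$, be such that $\bigoplus_k\SI_k$ is integral over $\SI_0[f_1,\dots,f_n]$. For a nullcone we can take the basic invariants, or a homogeneous system of parameters. The scheme $Z$ defined by the $f_i$ is supported on the unstable locus. Put $r=d_1+\dots+d_n$.

\begin{theorem}\label{thm:rat}
The scheme $Z$ is a complete intersection of codimension $n$ with rational singularities iff every free $\xi$ with $\theta(\xi)>0$ satisfies
\[\Phi(\xi)\geq r\,\theta(\xi),\]
with strict inequality unless $G\cdot V_{\xi\leq0}$ has codimension $n$. The weak inequalities alone imply that $Z$ is a reduced complete intersection.
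\end{theorem}

\begin{proof}
Integrality gives $w(\fa_\theta)=\min_iw(f_i)/d_i$ for all $w$. Necessity follows by applying Lemma \ref{lem:jets}(c) to $\nu_\xi$ and using Lemma \ref{lem:upper}.

Conversely, the weak inequalities give $A(w)\geq r\,w(\fa_\theta)$ for all $w$, by Proposition \ref{prop:key}. So $Z$ is a reduced complete intersection by Lemma \ref{lem:jets}. Suppose equality holds for a valuation $w$ with centre $W$. Then $W$ is a log canonical centre, so it is $G$-stable. The free $\xi$ given by Proposition \ref{prop:key} satisfies $\Phi(\xi)=A(w)=r\,\theta(\xi)$, whence $W=G\cdot V_{\xi\leq0}$. By hypothesis $W$ has codimension $n$, and Lemma \ref{lem:jets}(c) applies.
\end{proof}

\begin{remark}
The dimension of $G\cdot V_{\xi\leq0}$ is that of $V_{\xi\leq0}+\g y$ for general $y\in V_{\xi\leq0}$. So the criterion consists of linear inequalities and two rank computations on each of finitely many cones.

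It covers all the zero sets considered in \cite{lor}. Indeed, the fundamental semi-invariants of a reductive prehomogeneous space have linearly independent weights. Any subset of them therefore generates the invariants of the identity component of the common kernel of their weights.
\end{remark}

\begin{example}
Take the adjoint representation of a semisimple group with Borel subgroup $B$. Here $r=\dim B$. For $\xi=(\xi_0,1)$ with $\xi_0$ dominant, we have
\[\Phi(\xi)=\dim B+\sum_{\rho>0}(1-\rho(\xi_0))_+,\]
where $\rho$ runs over the positive roots. If $\Phi(\xi)=r$, then $V_{\xi\leq0}$ is the nilradical of a Borel subalgebra, and $G\cdot V_{\xi\leq0}$ is the whole nilpotent cone. This recovers the theorem of \cite{hess1}.
\end{example}

Lemma \ref{lem:jets} also leads to a criterion in terms of Bernstein--Sato polynomials. For $n=1$ it is due to Saito \cite{saito}.

\begin{proposition}\label{prop:b}
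Let $f_1,\dots,f_n$ be non-constant polynomials on $V$, and let $b(s)$ be the Bernstein--Sato polynomial of $f=f_1\cdots f_n$. Suppose that $b(s)$ has no root larger than $-1$, and that $-1$ has multiplicity at most $n$. Then the scheme $Z$ defined by $f_1,\dots,f_n$ has pure codimension $n$ and rational singularities.
\end{proposition}

\begin{proof}
The negative of the largest root is the log canonical threshold \cite[Theorem 10.6]{kol97}. So $(V,\operatorname{div}f)$ is log canonical, and $Z$ is reduced of pure codimension $n$ by Lemma \ref{lem:jets}. If Lemma \ref{lem:jets}(b) fails, some log canonical centre $W$ is properly contained in a component $Z_0$ of $Z$.

The pair has simple normal crossings at the generic point of $Z_0$. Take a crepant dlt modification that is an isomorphism there. The strict transform of $Z_0$ is a stratum of codimension $n$, and it contains a stratum lying over $W$ \cite[Corollary 4.42]{kol13}. So $n+1$ boundary divisors $x_i=0$ meet transversally at a smooth point. Near this point, $|f|^{2s}$ times the volume form is comparable to $\prod_{i=1}^{n+1}|x_i|^{2N_i(s+1)-2}$, with all $N_i>0$. Hence for a suitable cutoff function $\varphi\geq0$, the integral $\int|f|^{2s}\varphi$ is at least a constant times $(s+1)^{-n-1}$ as $s$ decreases to $-1$.

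On the other hand, $b(s)|f|^{2s}=P(s)(f|f|^{2s})$ for a holomorphic differential operator $P(s)$, and $f|f|^{2s}$ is locally integrable for $\operatorname{Re}s>-3/2$. So the pole at $-1$ has order at most $n$, a contradiction.
\end{proof}

The following was conjectured in \cite{lor}, in the remark after Conjecture 1. We use the notation of that paper: $\underline e^i$ are the standard basis vectors, $\underline e$ is their sum, and
\[[s]^{\gamma}_{a,b}=\prod_{i=a+1}^b\ \prod_{j=0}^{\gamma\cdot\underline m-1}(\gamma\cdot\underline s+i+j).\]

\begin{corollary}\label{cor:b}
Let $f_1,\dots,f_n$ be semi-invariants of a reductive prehomogeneous space whose $b$-function of several variables is
\[b_{\underline m}(\underline s)=\prod_{i=1}^n[s]^{\underline e^i}_{0,k_i}\prod_j[s]^{\gamma^j}_{a_j,b_j},\qquad\text{with }\ \underline e\cdot\gamma^j\leq a_j\ \text{ for all }j.\]
Then their zero scheme is a complete intersection with rational singularities.
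\end{corollary}

\begin{proof}
The Bernstein--Sato polynomial of $f_1\cdots f_n$ divides $b_{\underline e}(s,\dots,s)$. The first product contributes the root $-1$ at most $n$ times. All other roots are smaller than $-1$, so Proposition \ref{prop:b} applies.
\end{proof}

\section{Zero sets of semi-invariants for quivers}\label{sec:quiv}

Let $Q$ be a finite quiver with Euler form $\langle\,,\rangle$. Take $V=\Rep(Q,\alpha)$ and $G=\GL(\alpha)$. We identify a linear form $\theta$ on dimension vectors, satisfying $\theta(\alpha)=0$, with the character $\prod_x\det(g_x)^{-\theta_x}$. By \cite{king}, a representation is semistable iff $\theta\leq0$ on its subrepresentations. As before, we assume that semistable representations exist.

Write $\hom(\beta,\gamma)$ and $\ext(\beta,\gamma)$ for the generic dimensions of $\Hom$ and $\Ext$. Let $Z_\beta\subset V$ be the irreducible closed set of representations having a subrepresentation of dimension $\beta$. Its normal space at a general pair $N\subset M$ is $\Ext(N,M/N)$, so $\codim Z_\beta=\ext(\beta,\alpha-\beta)$ (see \cite{scho2}). Let $I_\beta^{(k)}$ be the $k$-th symbolic power of its ideal, which is the unit ideal for $k\leq0$.

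An integral $\xi$ grades the vector spaces at the vertices. Let $\beta_i$ be the dimension vector of the part of degree at most $i$. Summation by parts gives
\begin{equation}\label{eq:steps}
\theta(\xi)=\sum_i\theta(\beta_i),\qquad\Phi(\xi)=-\sum_i\langle\beta_i,\alpha-\beta_i\rangle.
\end{equation}

\begin{theorem}\label{thm:quiver}
For every $Q$, $\alpha$, $\theta$ as above and every $c>0$,
\[\mathcal J(\fa_\theta^c)=\bigcap_{\theta(\beta)>0}I_\beta^{(\lfloor c\,\theta(\beta)\rfloor+1-\ext(\beta,\alpha-\beta))},\qquad\lct(\fa_\theta)=\min_{\theta(\beta)>0}\frac{\ext(\beta,\alpha-\beta)}{\theta(\beta)},\]
where $\beta$ runs over the dimension vectors with $0\leq\beta\leq\alpha$.
\end{theorem}

\begin{proof}
Let $\xi_\beta$ have degree $0$ on a subspace of dimension $\beta$ and degree $1$ on a complement. Then $\val_{\xi_\beta}$ is the order of vanishing along $V_{\xi_\beta\leq0}$. So $\nu_{\xi_\beta}$ is the multiplicity $\ord_{Z_\beta}$ at a general point of $Z_\beta=G\cdot V_{\xi_\beta\leq0}$. If $\theta(\beta)>0$, this valuation has log discrepancy $\codim Z_\beta$, and its value on $\fa_\theta$ is at least $\theta(\beta)$ by Lemma \ref{lem:upper}. This proves the inclusion $\subset$.

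Conversely, let $\xi$ be free and integral with $\theta(\xi)>0$. Take $u\in V_{\xi\geq0}$ killed by no non-zero element of $\g_{\xi>0}$. The part of degree greater than $i$ is a subrepresentation $u_{>i}$ of $u$. Any morphism $u/u_{>i}\to u_{>i}$ is an element of $\g_{\xi>0}$ that kills $u$. Hence $\hom(\beta_i,\alpha-\beta_i)=0$, and (\ref{eq:steps}) becomes $\Phi(\xi)=\sum_i\codim Z_{\beta_i}$.

The weights of $\val_\xi$ are the sums of the weights of the $\val_{\xi_{\beta_i}}$, so $\nu_\xi\geq\sum_i\ord_{Z_{\beta_i}}$. For $h$ in the stated intersection we get
\[\nu_\xi(h)+\Phi(\xi)\geq\sum_i\big(\ord_{Z_{\beta_i}}h+\codim Z_{\beta_i}\big)>c\sum_i\theta(\beta_i).\]
Here the comparison holds term by term, and is strict when $\theta(\beta_i)>0$. Now Theorem \ref{thm:main} applies.
\end{proof}

\begin{example}
Take the Kronecker quiver with $m\geq2$ arrows, $\alpha=(n,n)$ and $\theta=(1,-1)$. The unstable locus is the nullcone of $\SL_n\times\SL_n$ on $m$-tuples of matrices. For $\beta=(a,b)$ with $d=a-b>0$ we have $a(n-b)\geq nd$, and so
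\[\ext(\beta,\alpha-\beta)\geq-\langle\beta,\alpha-\beta\rangle=(m-2)\,a(n-b)+d(n+d)\geq d\,\big((m-1)n+d\big).\]
Equality holds throughout for $\beta=(1,0)$. Thus $\lct(\fa_\theta)=(m-1)n+1$, which is the codimension of the nullcone.
\end{example}

From now on $Q$ has no oriented cycles, and $\alpha$ is sincere and prehomogeneous, with generic representation $T=\bigoplus T_i^{\oplus\lambda_i}$. Let $S_1,\dots,S_n$ be the simple objects of the exact abelian subcategory
\[T^\perp=\{Y:\Hom(T,Y)=\Ext(T,Y)=0\}.\]
For $M\in V$, the spaces $\Hom(M,S_j)$ and $\Ext(M,S_j)$ are the kernel and cokernel of a square matrix $d_j(M)$. The determinants $f_j=\det d_j$ are irreducible, and they freely generate the ring of semi-invariants \cite{scho1}. The weight of $f_j$ is $\theta_j=-\langle-,\underline{\dim}\,S_j\rangle$. For $J\subset\{1,\dots,n\}$, let $Z_J$ be the zero scheme of the $f_j$ with $j\in J$.

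\begin{theorem}\label{thm:bn}
The following hold:
\begin{itemize}
\item[(a)] The pair $(V,\sum_{j\in J}\operatorname{div}f_j)$ is log canonical iff for all integers $h_j\geq0$
\[\codim\{M:\dim\Hom(M,S_j)\geq h_j\text{ for all }j\in J\}\geq\textstyle\sum_{j\in J}h_j.\]
In this case $Z_I$ is a reduced complete intersection for every $I\subset J$.
\item[(b)] The hypersurface $f_j=0$ has rational singularities iff for all $h\geq2$
\[\codim\{M:\dim\Hom(M,S_j)\geq h\}>h.\]
\end{itemize}
\end{theorem}

\begin{proof}
The multiplicity of $f_j$ at $M$ is at least $\dim\Hom(M,S_j)$. Applying this to the order of vanishing along a component of the given locus proves necessity in (a), and also in (b) by Lemma \ref{lem:jets}. For a subrepresentation $N\subset M$ we have
\begin{equation}\label{eq:hom}
\theta_j(N)\leq\dim\Ext(N,S_j)\leq\dim\Ext(M,S_j)=\dim\Hom(M,S_j).
\end{equation}

(a) Put $\theta=\sum_{j\in J}\theta_j$. Weight spaces of semi-invariants have dimension at most one, so $\fa_\theta=(\prod_{j\in J}f_j)$. By (\ref{eq:hom}) and the hypothesis, $\codim Z_\beta\geq\sum_j\theta_j(\beta)_+\geq\theta(\beta)$. So the pair is log canonical by Theorem \ref{thm:quiver}. The last claim follows from Lemma \ref{lem:jets}.

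(b) Write $f=f_j$ and $\theta=\theta_j$, and let $D$ be the hypersurface. By (a), the pair $(V,D)$ is log canonical. By Lemma \ref{lem:jets}, it suffices to show that a valuation $w$ with $A(w)=w(f)$ has centre $D$.

View the point $v\in V(O)$ of $w$ as a representation $M$ on free $O$-modules, and evaluate $\theta$ on torsion representations by means of lengths. For a subrepresentation $M'\subset M$ of finite colength,
\[w(f)=\ord f(M')-\theta(M/M').\]
So we may choose $M_0$ that maximizes $-\theta(M/M_0)$ and is maximal with this property. Its reduction $\bar M_0$ is semistable, since otherwise the preimage of a destabilizing subrepresentation would give a larger value. Hence $w(f)=-\theta(C)$, where $C=M/M_0$. By maximality, $\theta<0$ on all non-zero subrepresentations of $C$.

The Smith normal form of $M_0\subset M$ gives $v\in g\Lambda_\xi$, with $g\in G(O)$ and $\xi$ given by the elementary divisors. For $i\geq0$, the vector $\alpha-\beta_i$ is the dimension vector of $U_i=C[\tau^{i+1}]/C[\tau^i]$, where brackets denote kernels. We have embeddings $U_i\subset C[\tau]\subset\bar M_0$. Now $\theta<0$ on the non-zero subrepresentations of $U_i$, while $\theta\geq0$ on the quotients of $\bar M_0$. So $\Hom(\bar M_0/U_i,U_i)=0$, and $\hom(\beta_i,\alpha-\beta_i)=0$. By Lemma \ref{lem:lower} and (\ref{eq:steps}),
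\[w(f)=A(w)\geq\Phi(\xi)=\sum_i\codim Z_{\beta_i}\geq\sum_i\theta(\beta_i)=w(f).\]
Thus $\codim Z_{\beta_i}=\theta(\beta_i)$ for all $i$. When $U_i\neq0$, the hypothesis and (\ref{eq:hom}) force $\theta(\beta_i)=1$ and $Z_{\beta_i}=D$.

Take a general $X\in D$. Then $\dim\Hom(X,S_j)=1$, so $\theta\leq1$ on the subrepresentations of $X$. For each $i$ with $U_i\neq0$, there is $N_i\subset X$ of dimension $\beta_i$ such that $\theta<0$ on the non-zero subrepresentations of $X/N_i$. Indeed, this is an open condition on the quotient, and $U_i$ satisfies it. From $\theta(N_i+N_k)+\theta(N_i\cap N_k)=2$ we get $\theta((N_i+N_k)/N_i)=0$. Hence $N_k\subset N_i$, and by symmetry all these $\beta_i$ coincide. Therefore $G\cdot V_{\xi\leq0}=D$. The centre of $w$ is $G$-stable, so it equals $D$ by the equality case of Lemma \ref{lem:lower}.
\end{proof}

For a Dynkin quiver, the condition in (a) says that $\dim\Ext(M,M)\geq\sum_{j\in J}\dim\Hom(M,S_j)$ for all $M\in V$. It fails for the component $N_1$ of the non-reduced $E_8$ example in \cite{lor}, as it must.

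We end with the case of large multiplicities. Put $\sigma=\sum_j\underline{\dim}\,S_j$. This vector depends on the $T_i$ but not on the $\lambda_i$.

\begin{theorem}\label{thm:stable}
Suppose $\lambda_i>\sum_x\sigma_x^2$ for all $i$. Then every $Z_J$, and in particular the nullcone, is an irreducible complete intersection with rational singularities. Consequently, all orbit closures of codimension one have rational singularities.
\end{theorem}

\begin{proof}
Put $Y=\bigoplus_{j\in J}S_j$ and $H_j=\bigoplus_x\Hom(\C^{\alpha_x},S_j(x))$. Define
\[\tilde I\subset V\times\textstyle\prod_{j\in J}(H_j\setminus0)\]
by the equations $d_j(M)\phi_j=0$. There are $\sum\dim H_j$ equations, and $\tilde I$ has points over $M=0$. Let $R=\C[t]/(t^m)$. Every component of the jet scheme $\tilde I(R)$ has dimension at least $m\dim V$.

A point of $\tilde I(R)$ is a morphism $\phi:M\to Y\otimes R$ with all $\phi_j\not\equiv0\pmod t$. Fix its image $U$, and let $c$ be the vector of lengths of $C=(Y\otimes R)/U$. We first choose the surjections $R^{\alpha_x}\to U_x$, and then solve the linear equations for $M$. This shows that the points with image $U$ form a set of dimension at most
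\[m\dim V+\langle\alpha,m\,\underline{\dim}\,Y-c\rangle=m\dim V-\langle\alpha,c\rangle.\]
For given $c$, the submodules $U$ vary in a family of dimension at most $\sum_x\sigma_xc_x$.

Each non-zero layer $C'=t^kC/t^{k+1}C$ is a quotient of $C/tC=Y/\operatorname{im}\bar\phi$. So $\Ext(T,C')=0$, and $\langle\alpha,\underline{\dim}\,C'\rangle=\dim\Hom(T,C')$. If this number were zero, then $C'$ would lie in $T^\perp$ and would have some $S_j$ as a quotient. This would force $\phi_j\equiv0\pmod t$. Hence
\[\langle\alpha,\underline{\dim}\,C'\rangle\geq\min_i\lambda_i>\textstyle\sum_x\sigma_x\dim C'(x).\]
Summing over the layers, we see that the points with $c\neq0$ form a set of dimension less than $m\dim V$. The points with $c=0$ form a smooth irreducible open subscheme of dimension $m\dim V$. So $\tilde I$ is a reduced local complete intersection with irreducible jet schemes. It has rational singularities by \cite{mus}, and so does its image $I\subset V\times\prod_j\mathbb P(H_j)$.

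Let $p:I\to V$ be the projection. On $V\times\mathbb P(H_j)$, the Koszul complex of the equations $d_j(M)\phi_j$ has direct image $\mathcal O_V\xrightarrow{f_j}\mathcal O_V$, since only its two extreme terms have cohomology. By the K\"unneth formula, $Rp_*\mathcal O_I$ is the Koszul complex of $(f_j)_{j\in J}$. The former has no cohomology in negative degrees, and the latter has none in positive degrees. So the $f_j$ form a regular sequence, and $Rp_*\mathcal O_I=\mathcal O_{Z_J}$. Thus $Z_J$ is integral, and it has rational singularities by the splitting criterion of \cite[Theorem 1]{kovacs}.

Finally, an orbit closure of codimension one is defined by an irreducible semi-invariant, that is, by one of the $f_j$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ahh} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
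\bibitem{budur} N. Budur, \emph{Rational singularities, quiver moment maps, and representations of surface groups}, arXiv:1809.05180.
\bibitem{cw} C. Chang and J. Weyman, \emph{Representations of quivers with free module of covariants}, J. Pure Appl. Algebra 192 (2004).
\bibitem{docampo} R. Docampo, \emph{Arcs on determinantal varieties}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{elm} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).
\bibitem{hls} D. Halpern-Leistner and S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).
\bibitem{hss} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, arXiv:2108.07306.
\bibitem{hess1} W. Hesselink, \emph{Cohomology and the resolution of the nilpotent variety}, Math. Ann. 223 (1976).
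\bibitem{hess2} W. Hesselink, \emph{Desingularizations of varieties of nullforms}, Invent. Math. 55 (1979).
\bibitem{howald} J. Howald, \emph{Multiplier ideals of monomial ideals}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{johnson} A. Johnson, \emph{Multiplier ideals of determinantal ideals}, Ph.D. thesis, University of Michigan, 2003.
\bibitem{kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem{king} A. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994).
\bibitem{kol97} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1 (1997).
\bibitem{kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.
\bibitem{km} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{kostant} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
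\bibitem{kovacs} S. Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. 102 (2000).
\bibitem{ks} H. Kraft and G. W. Schwarz, \emph{Representations with a reduced null cone}, arXiv:1112.3634.
\bibitem{langton} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem{lor} A. C. L\H{o}rincz, \emph{Singularities of zero sets of semi-invariants for quivers}, arXiv:1509.04170.
\bibitem{mus} M. Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001).
\bibitem{rz1} C. Riedtmann and G. Zwara, \emph{On the zero set of semi-invariants for quivers}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).
\bibitem{rz2} C. Riedtmann and G. Zwara, \emph{On the zero set of semi-invariants for tame quivers}, Comment. Math. Helv. 79 (2004).
\bibitem{saito} M. Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. 295 (1993).
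\bibitem{scho1} A. Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. 43 (1991).
\bibitem{scho2} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. 65 (1992).
\bibitem{weyman} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge University Press, 2003.
\end{thebibliography}

\end{document}
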